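\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\cp}{\mathsf{cap}}
\newcommand{\dm}{\mathsf{dem}}
\newcommand{\sep}{\mathsf{sep}}
\newcommand{\viol}{\mathsf{viol}}
\newcommand{\ud}{\,\mathrm{d}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Hardness of Sparsest Cut in terms of treewidth]{Sparsest Cut on graphs of treewidth $k$ is hard to approximate within $(\log k)^{\frac12-\e}$}
\author{Claude}
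\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $\e>0$, no polynomial-time algorithm approximates the Sparsest Cut Problem on graphs of treewidth $k$ within a factor of $(\log k)^{1/2-\e}$, unless $\mathsf{NP}$ has subexponential-time algorithms. Thus, when size is measured by treewidth, the exponent $\frac12$ in the integrality gap of the Goemans--Linial relaxation is a barrier for every efficient algorithm. The theorem follows from a \emph{demand-versus-excess inequality}. We turn a formula into a two-terminal network on $\exp(N^{1+o(1)})$ vertices. If the formula is satisfiable, then some minimum cut between the terminals separates a constant fraction of the demand. If it is far from satisfiable, then every nearly minimum cut separates only a fraction $N^{-1/2+o(1)}$. The network is built from Poisson disjunctions of rare predicates. The square root comes from an isoperimetric inequality of Margulis--Talagrand type.
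\end{abstract}

\maketitle

\section{Introduction}

Let $n\in\N$. An instance of the \emph{Sparsest Cut Problem} assigns to each pair $i<j$ in $\{1,\ldots,n\}$ a rational capacity $C_{ij}\ge 0$ and a rational demand $D_{ij}\ge 0$. A \emph{cut} is a function $F:\{1,\ldots,n\}\to\{0,1\}$. Write
\[
\cp(F)=\sum_{i<j}C_{ij}|F(i)-F(j)|,\qquad \dm(F)=\sum_{i<j}D_{ij}|F(i)-F(j)|.
\]
The task is to estimate
\[
\OPT=\min_{F:\ \dm(F)>0}\ \frac{\cp(F)}{\dm(F)}.
\]
An algorithm approximates the problem within a factor $\rho$ if its output satisfies $\ALG\le\OPT\le\rho\,\ALG$.

The best known polynomial-time algorithm for general instances is the semidefinite program of Goemans and Linial. Its integrality gap is of order $\sqrt{\log n}$. The lower bound is due to Naor and Young~\cite{NY17}. The upper bound is due to Chang, Naor and Ren~\cite{CNR25}, following~\cite{ARV09,ALN08}. This determines the behavior of one algorithm. As emphasized in~\cite{NY17}, the underlying question is what \emph{any} polynomial-time algorithm can achieve. Here the published results are much weaker. Every constant factor is now known to be $\mathsf{NP}$-hard, by~\cite{CKKRS06,KV15} together with~\cite{OAI-UG}, and by~\cite{OAI-hard} even for uniform demands.

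We obtain a hardness result with the exponent $\frac12$. The size parameter is the treewidth of the \emph{graph of the instance}, whose edges are the pairs with $C_{ij}+D_{ij}>0$. This graph contains the capacity graph, so the result also applies when one counts only capacities, as is customary.

\begin{thm}\label{thm:main}
Assume that $\mathsf{NP}\not\subseteq\bigcap_{\gamma>0}\mathsf{DTIME}(2^{M^\gamma})$, where $M$ is the input length. Fix $\e\in(0,\frac12)$. Then no polynomial-time algorithm, given an instance and a tree decomposition of its graph of width $k\ge 3$, approximates $\OPT$ within a factor of $(\log k)^{\frac12-\e}$.
\end{thm}

The proof gives the same statement for pathwidth and for treedepth. It does \emph{not} give the exponent $\frac12$ in terms of the number of vertices. Our instances have many more than $k$ vertices, and in terms of $n$ they yield the factor $(\log n)^{\frac13-\e}$. Section~\ref{sec:history} discusses this, along with earlier work and the sources of the ideas that we use.

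\subsection{A demand-versus-excess inequality}
We start from the following form of the PCP theorem~\cite{AS98,ALMSS98}. Consider 3CNF formulas $\Phi$ with at most $M$ variables and at most $M$ clauses, each clause containing three distinct variables. For some universal $c_0>0$, it is $\mathsf{NP}$-hard to distinguish satisfiable formulas from those in which every assignment violates at least a fraction $c_0$ of the clauses. We call the latter formulas \emph{far}.

A \emph{network} is an instance of Sparsest Cut with two distinguished vertices $\bot$ and $\top$, called its terminals. For a cut $F$ put $\sep(F)=|F(\top)-F(\bot)|$. In our networks every cut satisfies $\cp(F)\ge\sep(F)$. We call $\cp(F)-\sep(F)$ the \emph{excess} of $F$.

\begin{thm}\label{thm:network}
There is a universal constant $A\ge1$ with the following property. Fix $\delta\in(0,\frac1{10})$ and $d\in\N$, and let $M$ be large enough. For a number $N$ with $M^{1/(\delta d)}\le N\le 2M^{1/(\delta d)}$, one can construct from $\Phi$, in time $\exp(O(N^{1+2\delta}))$, a network on at most $\exp(N^{1+2\delta})$ vertices such that:
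\begin{enumerate}
\item Every cut satisfies $\cp(F)\ge\sep(F)$.
\item If $\Phi$ is satisfiable, then some cut satisfies $\cp(F)=\sep(F)=1$ and $\dm(F)\ge\frac1{100}$.
\item If $\Phi$ is far, then every cut satisfies
\begin{equation}\label{eq:main}
\dm(F)\le N^{A\delta}\left(\frac{\sep(F)}{\sqrt N}+\cp(F)-\sep(F)\right).
\end{equation}
\end{enumerate}
\end{thm}

\subsection{From the inequality to inapproximability}
We deduce Theorem~\ref{thm:main} by nesting copies of the network, as in~\cite{LR10,GTW13}. A cut of zero excess can collect demand at every level of the nesting while paying for its capacity only once.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $H$ be the network of Theorem~\ref{thm:network} and put $L=\lceil\sqrt N\rceil$. Let $H_0$ be a single edge of capacity $1$, with no demand. To obtain $H_\ell$ from $H_{\ell-1}$, replace each edge $e$ of capacity $c_e>0$ by a copy of $H$ whose terminals are the endpoints of $e$. Multiply the capacities and demands of this copy by $c_e$, and retain the demands of $H_{\ell-1}$. Our instance is $H_L$.

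The vertex sets of the copies of $H$ are the bags of a tree decomposition of the graph of $H_L$. Its width $k$ satisfies $\log k\le N^{1+2\delta}$. Its depth is $L$, so the logarithms of the pathwidth and of the treedepth are also $O(N^{1+2\delta})$. The number of vertices $n$ satisfies $\log n=O(N^{\frac32+2\delta})$.

Suppose that $\Phi$ is satisfiable. Separate the endpoints of $H_0$ and extend the cut one level at a time. On a copy whose terminals are separated, use the cut from (2) or its complement. On any other copy, use a constant. The capacity remains $1$, and each level contributes demand at least $\frac1{100}$. Hence $\OPT\le100/\sqrt N$.

Suppose that $\Phi$ is far, and let $F$ be a cut of $H_L$. Let $m_\ell$ be the capacity in $H_\ell$ of the restriction of $F$. By (1) we have $m_0\le m_1\le\cdots\le m_L=\cp(F)$. Multiply~\eqref{eq:main} by $c_e$ and sum over the copies created at level $\ell$. This bounds their separated demand by $N^{A\delta}(m_{\ell-1}/\sqrt N+m_\ell-m_{\ell-1})$. Summing over $\ell$,
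\[
\dm(F)\le N^{A\delta}\Big(\frac{L}{\sqrt N}+1\Big)m_L\le 3N^{A\delta}\cp(F).
\]

The values of $\OPT$ in the two cases therefore differ by a factor of at least $N^{\frac12-A\delta}/300$. If $\delta$ is small enough in terms of $\e$ and $M$ is large, this exceeds both $(\log k)^{\frac12-\e}$ and $(\log n)^{\frac13-\e}$. A polynomial-time algorithm with either ratio would distinguish the two cases in time $\exp(O(N^2))=\exp(O(M^{2/(\delta d)}))$. Since $d$ is arbitrary and $\delta$ does not depend on it, this contradicts the assumption.
\end{proof}

\subsection{Overview of the proof of Theorem~\ref{thm:network}}
The vertices of the network are Boolean predicates of an assignment to $\Phi$. The capacities are the edge frequencies of a random path from ``false'' to ``true'' along which each predicate implies the next. Evaluation at an assignment cuts such a path exactly once. An arbitrary cut has small excess only if it nearly respects the implications.

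A typical vertex is a disjunction of about $N$ independent predicates, each true with probability $1/N$. Suppose that a cut separates much of the demand. By isoperimetry, there are two possibilities. The first is that inserting a random rare predicate changes the cut with probability about $N^{-1/2}$ or more. This already forces the path to cross the cut about $\sqrt N$ times. The second is that, at about an $N^{-1/2}$ fraction of the vertices or more, some non-negligible set of rare predicates changes the cut upon insertion.

To handle the second case we also insert slightly weaker predicates, which are true with probability $N^{-1+O(\delta)}$. We arrange that, when $\Phi$ is far, every non-negligible set of rare predicates implies a fraction $N^{-O(\delta)}$ of \emph{all} the weaker ones. The path makes $N^{1-O(\delta)}$ such insertions, so it again crosses the cut about $\sqrt N$ times.

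This expansion property is built in four steps, which alternate between conjunctions and disjunctions. An algebraic encoding gives a small constant gap (Section~\ref{sec:code}). Conjunctions make the gap an arbitrarily large constant (Section~\ref{sec:and}). Disjunctions turn it into almost complete expansion (Section~\ref{sec:or}). A tensor power then gives the required exponents (Section~\ref{sec:tensor}). The first three steps cost very large constants, but these do not enter the exponents.

\section{Proof of Theorem~\ref{thm:network}}

\subsection{Predicates and Poisson processes}
A \emph{predicate} is a formal expression that takes a value in $\{0,1\}$ at each assignment $z$ to the variables of $\Phi$. For a finite multiset $X$ of predicates, $\bigwedge X$ and $\bigvee X$ are again predicates. Sums of multisets are written with $+$. An \emph{implication} is a pair $(P,Q)$ of predicates such that $P(z)\le Q(z)$ for every $z$.

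A \emph{coloring} is an arbitrary function $F$ from predicates to $\{0,1\}$. It may give different colors to logically equivalent expressions. If $\mu$ is a law on predicates and $\pi$ is a law on implications, write
\[
\mu(F)=\int F\ud\mu,\qquad \viol_\pi(F)=\int\big(F(P)-F(Q)\big)_+\ud\pi(P,Q).
\]
We use the same notation for $[0,1]$-valued functions. The law $\mu$ has \emph{density} $a$ if at every satisfying assignment a $\mu$-random predicate is true with probability $a$. The densities specified below are numbers that do not depend on $\Phi$. More generally, a \emph{constant} may depend on $d$, on $\delta$ and on the parameters of the statement at hand, but not on $\Phi$ or $M$. The notation $O(\cdot)$ hides universal factors unless we say otherwise.

Let $Y$ be a Poisson process with finite intensity $\Lambda$ on a countable set. We use the Mecke formula
\[
\E\sum_{h\in Y}f(Y-h,h)=\int\E f(Y,h)\ud\Lambda(h),
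\]
and the Margulis--Russo formula: for bounded $F$, the derivative of $\E F(Y)$ as the intensity moves in the direction $\Lambda'$ is $\int\E[F(Y+h)-F(Y)]\ud\Lambda'(h)$. See~\cite{LP18} for both. We also use Wu's inequality~\cite{Wu00}: if $g>0$ is bounded and $\rho_Y(h)=g(Y+h)/g(Y)$, then
\begin{equation}\label{eq:wu}
\E\Big[g(Y)\log\frac{g(Y)}{\E g(Y)}\Big]\le\E\Big[g(Y)\int\big(\rho_Y\log\rho_Y-\rho_Y+1\big)\ud\Lambda\Big].
\end{equation}
If $g\ge0$ never increases when a point is added, then~\eqref{eq:wu} remains true, with integrand $0$ where $g(Y)=0$. To see this, apply it to $g+\e$ and let $\e\to0$.

The following is a Poisson version of the inequalities of Margulis~\cite{Mar74} and Talagrand~\cite{Tal93}.

\begin{lem}\label{lem:iso}
Let $F$ take values in $\{0,1\}$, and put $I=\Lambda(\{h:\ F(Y+h)\ne F(Y)\})$. Then
\[
\Var F(Y)\le 3\,\E\min\{I,\sqrt I\}.
\]
\end{lem}

\begin{proof}
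Give the points of $Y$ independent uniform arrival times in $[0,1]$. Let $(\mathcal F_s)$ be the resulting filtration and put $G_s=\E[F(Y)\mid\mathcal F_s]$. An arrival of $h$ at time $s$ makes $G$ jump by $\E[F(Y+h)-F(Y)\mid\mathcal F_{s-}]$. Let $\omega_s$ be the $L_2(\Lambda)$ norm of this function of $h$. The predictable quadratic variation of $G$ is $\int\omega_s^2\ud s$. By Minkowski's inequality, $\omega_s\le\E[\sqrt I\mid\mathcal F_s]$ almost surely for each $s$.

Let $\psi(x)=x^2$ on $[0,1]$ and $\psi(x)=2x-1$ on $[1,\infty)$. This function is convex and increasing, so $\psi(\omega_s)\le Z_s$, where $Z_s=\E[\psi(\sqrt I)\mid\mathcal F_s]$. Let $\tau$ be the first time at which $Z_s>1$, or $1$ if there is no such time. Before time $\tau$ we have $\omega_s^2\le Z_s$, and hence $\E(G_\tau-G_0)^2\le Z_0$. Doob's inequality gives $\E(G_1-G_\tau)^2\le\frac14\Prb(\tau<1)\le\frac14Z_0$. So $\Var F(Y)\le\frac54Z_0$. It remains to note that $\psi(\sqrt I)\le2\min\{I,\sqrt I\}$.
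\end{proof}

\subsection{Calibrated colorings}\label{sec:code}
Evaluation at a satisfying assignment is a coloring that respects all implications and has the prescribed means. Our first step is a converse.

\begin{prop}\label{prop:code}
There are a constant $\theta>0$, laws $\mu_1,\ldots,\mu_5$ on predicates with constant densities $a_1,\ldots,a_5\in(0,1)$, and a law $\pi_1$ on implications whose marginals are mixtures of the $\mu_j$, with the following property. If $\Phi$ is far, then no coloring $F$ satisfies
\begin{equation}\label{eq:calibrated}
\max_j|\mu_j(F)-a_j|\le\theta\qquad\text{and}\qquad\viol_{\pi_1}(F)\le\theta.
\end{equation}
Each of these laws is sampled by one uniform choice among at most $\exp(BM^{1/d})$ possibilities, for a constant $B$.
\end{prop}

\begin{proof}
\emph{The code.} Let $\F$ be a field of characteristic $2$ whose size $q>d+1$ is a large constant, and let $\tr:\F\to\F_2$ be the trace. Put $m=\lceil dM^{1/d}\rceil$, so that $\binom md\ge M$. Index the variables of $\Phi$ by distinct $d$-element subsets $S$ of $\{1,\ldots,m\}$. For a matrix $U\in\F^{d\times m}$, let $U_S$ be its submatrix with columns $S$. Define
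\[
f_z(U)=\sum_S z_S\det U_S,\qquad w_z(U,c)=\tr\big(cf_z(U)\big)\quad(c\in\F).
\]
A pair $p=(U,c)$ is called a \emph{position}. For $b\in\F_2$, the \emph{literal} $\langle p,b\rangle$ is the predicate $w_z(p)=b$.

Choose $U\in\F^{d\times m}$, $v\in\F^d$, $v'\in\F^m$ and $c,x_1,x_2,x_3\in\F$ uniformly and independently. Put $V=v(v')^{\mathsf T}$, and for $\{i,j,l\}=\{1,2,3\}$ define
\[
p_i=\big(U+x_iV,\ c(x_j+x_l)\big).
\]
The law of $(p_1,p_2,p_3)$ is invariant under permutations. Since $V$ has rank at most one, $x\mapsto f_z(U+xV)$ is affine. Also $\sum_i(x_j+x_l)=\sum_ix_i(x_j+x_l)=0$ in characteristic $2$. Therefore
\begin{equation}\label{eq:parity}
w_z(p_1)+w_z(p_2)+w_z(p_3)=0.
\end{equation}

Given $x_1\ne x_2$, the map $(c,x_3)\mapsto(c(x_2+x_3),c(x_1+x_3))$ is a bijection from $\{c\ne0\}$ onto the pairs of distinct scalars. So $(p_1,p_2)$ is within $O(1/q)$ in total variation of $((U,c_1),(U+V,c_2))$, where $c_1,c_2$ are uniform and independent. The eigenvalue of the walk $U\mapsto U+V$ at the character indexed by a matrix $W\ne0$ is $\Prb(Wv'=\mathbf 0)\le1/q$. Hence, for $[0,1]$-valued functions $g,g'$ and a uniform position $p$,
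\begin{equation}\label{eq:mix}
\E[g(p_1)g'(p_2)]=\E[g(p)]\,\E[g'(p)]+O(1/q).
\end{equation}

The code is also locally decodable. Let $E_S$ be the matrix with the identity in the columns $S$ and zeros elsewhere, so that $f_z(E_S)=z_S$. Fix distinct nonzero $y_0,\ldots,y_d\in\F$ and an element $c_*$ of trace $1$. Since $f_z$ has degree at most $d$, there are fixed interpolation coefficients $\beta_i\in\F$ such that for all $U$ and $c$,
\begin{equation}\label{eq:decode}
z_S=\sum_{i=0}^d\Big(w_z(E_S+y_iU,\,c)+w_z(E_S+y_iU,\,c+c_*\beta_i)\Big).
\end{equation}
When $U$ and $c$ are uniform, each position in~\eqref{eq:decode} is uniform.

\emph{The laws.} Let $b_1,b_2$ be uniform bits and write $P_i=\langle p_i,b_i\rangle$ for $i\in\{1,2\}$. Let $\mu_1$ be the law of a uniform literal. Let $\mu_2,\mu_3,\mu_4$ be the laws of $P_1$, $P_1\wedge P_2$ and $P_1\vee P_2$. These four laws have densities $\frac12,\frac12,\frac14,\frac34$.

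To sample $\mu_5$, choose a uniform clause. For each of its three variables, independently, sample the positions in~\eqref{eq:decode}. This gives $\ell=6(d+1)$ positions. Label them by bits, uniformly among the labelings whose decoded values satisfy the clause, and output the conjunction of the $\ell$ literals. The density is $a_5=\frac87 2^{-\ell}$. Each of the $\ell$ literals has law $\mu_1$.

Let $\pi_1$ be the uniform mixture of seven laws. Three have premise $P_1\wedge P_2$ and conclusion $P_1$, $P_2$ or $\langle p_3,b_1+b_2\rangle$. Three have premise $P_1$, $P_2$ or $\langle p_3,b_1+b_2+1\rangle$ and conclusion $P_1\vee P_2$. These are implications by~\eqref{eq:parity}. The seventh passes from a $\mu_5$-random conjunction to a uniformly chosen one of its literals.

\emph{Decoding a coloring.} Suppose that~\eqref{eq:calibrated} holds, and put $\zeta=\theta+1/q$. Outside an event of probability $O(\theta)$ we have $F(P_1\wedge P_2)\le F(P_1)F(P_2)$. By~\eqref{eq:calibrated} and~\eqref{eq:mix}, both sides have mean $\frac14+O(\zeta)$. So they are equal with probability $1-O(\zeta)$. In the same way, $F(P_1\vee P_2)=\max\{F(P_1),F(P_2)\}$ with probability $1-O(\zeta)$. Consequently, with probability $1-O(\zeta)$, the following rules hold for all $b_1,b_2$ and all orderings of $p_1,p_2,p_3$:
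\begin{align*}
F\langle p_1,b_1\rangle=F\langle p_2,b_2\rangle=1&\implies F\langle p_3,b_1+b_2\rangle=1,\\
F\langle p_1,b_1\rangle=F\langle p_2,b_2\rangle=0&\implies F\langle p_3,b_1+b_2+1\rangle=0.
\end{align*}

Call a position \emph{full} if both of its literals have color $1$, and \emph{empty} if both have color $0$. When the rules hold, it cannot be that $p_1$ is full and $p_2$ is empty. Indeed, if $p_3$ is not empty then the first rule makes $p_2$ full, and if $p_3$ is empty then the second rule makes $p_1$ empty. By~\eqref{eq:mix}, the fractions of full and of empty positions have product $O(\zeta)$. They differ by at most $2\theta$, because $|\mu_1(F)-\frac12|\le\theta$. So both are $O(\sqrt\zeta)$.

At a position $p$ that is neither full nor empty, let $w(p)$ be the bit with $F\langle p,w(p)\rangle=1$. Define $w$ arbitrarily elsewhere. Outside an event of probability $O(\ell\sqrt\zeta)$, a $\mu_5$-random conjunction can have color $1$ only if all its labels agree with $w$. The probability of this agreement is $a_5$ times the probability that decoding $w$ by~\eqref{eq:decode} satisfies the chosen clause. The three variables are decoded independently. So the latter probability is the expected fraction of clauses satisfied by a certain random assignment, and it is at most $1-c_0$. We get
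\[
a_5-\theta\le a_5(1-c_0)+O(\ell\sqrt\zeta).
\]
This is false if $\theta$ and $1/q$ are small enough in terms of $d$.
\end{proof}

\subsection{Conjunctions and an arbitrarily large gap}\label{sec:and}

\begin{prop}\label{prop:and}
For every $K\ge2$ there are a constant $\xi_2>0$, laws $\nu_0,\ldots,\nu_{11}$ on predicates with positive constant densities $\kappa_0,\ldots,\kappa_{11}$, and a law $\pi_2$ on implications, with the following property. Suppose that $\Phi$ is far and that $F$ is a coloring with $\viol_{\pi_2}(F)\le\xi_2$ and $\nu_0(F)\ge\kappa_0/K$. Then $\nu_i(F)\ge K\kappa_i$ for some $i$.
\end{prop}

\begin{proof}
For $s\in(0,\infty)^5$, let $X_s$ be a Poisson process with intensity $\sum_js_j\mu_j$. Each point is marked by the index $j$ that produced it, and $n_j(\cdot)$ counts the points with mark $j$. Colorings do not see the marks. We write $F(X)$ for $F(\bigwedge X)$. The law of $\bigwedge X_s$ has density
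\[
\kappa(s)=\exp\Big(-\sum_js_j(1-a_j)\Big).
\]

Let $T\ge4$ be a large constant. The law $\nu_0$ corresponds to $s=T\mathbf1$. The other eleven laws correspond to $s=\frac T2\mathbf1$ and to $s=T\mathbf1\pm\sqrt Te_j$, where $e_j$ is the $j$th coordinate vector. Let $X=X_{T\mathbf1}$, and split it by fair coin flips as $X=X'+X''$. Let $\pi_2$ be the equal mixture of the laws of
\[
\Big(\bigwedge X,\ \bigwedge X''\Big)\qquad\text{and}\qquad\Big(\bigwedge(X+P),\ \bigwedge(X+Q)\Big),
\]
where $(P,Q)\sim\pi_1$ is independent of $X$.

Suppose that $F$ satisfies the hypotheses but $\nu_i(F)<K\kappa_i$ for all $i$. Below, $o(1)$ tends to $0$ as $\xi_2\to0$ with $T$ fixed, uniformly in $\Phi$ and $F$. The notation $O_K(\cdot)$ hides a factor that depends only on $K$.

\emph{Step 1: monotonicity.} Let $\widetilde F(x)$ be the minimum of $F$ over the submultisets of $x$. For every $B\in\N$,
\[
\Prb\big(\widetilde F(X)\ne F(X)\big)\le\Prb(|X|>B)+2^{B+1}\xi_2.
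\]
So this probability is $o(1)$. By the Mecke formula and Cauchy--Schwarz, the same is true with $X+Q$ in place of $X$, for $Q\sim\mu_j$. Replace $F$ by $\widetilde F$. Now $F$ never increases when a point is added. The upper bounds on $\nu_i(F)$ still hold. Moreover $\nu_0(F)\ge\kappa_0/(2K)$ if $\xi_2$ is small, and
\begin{equation}\label{eq:almost monotone}
\E\big(F(X+P)-F(X+Q)\big)_+=o(1).
\end{equation}
Let $\E^*$ denote expectation conditioned on $F(X)=1$.

\emph{Step 2: the counts.} Fix $\sigma\in\{-1,1\}$ and let $s=T\mathbf1+\sigma\sqrt Te_j$. The likelihood ratio of $X_s$ with respect to $X$ is $(1+\sigma/\sqrt T)^{n_j}e^{-\sigma\sqrt T}$. Hence
\[
\E^*\Big(1+\frac\sigma{\sqrt T}\Big)^{n_j(X)}=e^{\sigma\sqrt T}\,\frac{\E F(X_s)}{\nu_0(F)}\le2K^2e^{\sigma a_j\sqrt T}.
\]
Put $Z=(n_j(X)-a_jT)/\sqrt T$. When $\sigma Z\ge0$ we have $(1+\sigma/\sqrt T)^{n_j(X)}e^{-\sigma a_j\sqrt T}\ge e^{|Z|/2-1}$. Using both signs gives $\E^*e^{|Z|/2}\le4eK^2$. Given $X$, the count $n_j(X')$ is binomial with parameters $n_j(X)$ and $\frac12$. It follows that
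\[
\E^*\Big|\frac2Tn_j(X')-a_j\Big|=O_K(T^{-1/2}).
\]

Define $g(x)=\E F(x+X')$. When $g(x)>0$, define
\[
\rho_x(P)=\frac{g(x+P)}{g(x)}\in[0,1],
\]
and abbreviate $\rho=\rho_{X''}$. By the Mecke formula, $\E^*[n_j(X')\mid X'']=\frac T2\mu_j(\rho)$. Therefore
\begin{equation}\label{eq:rho means}
\E^*|\mu_j(\rho)-a_j|=O_K(T^{-1/2}).
\end{equation}

\emph{Step 3: entropy.} The conditioned law of $X''$ has likelihood ratio $g/\nu_0(F)$ with respect to its original law. It is supported on $\{F=1\}$, which has original probability at most $K\kappa(\frac T2\mathbf1)$. So its relative entropy is at least $\frac T2\sum_j(1-a_j)-\log K$. By~\eqref{eq:wu}, the same relative entropy is at most $\frac T2\sum_j\E^*\mu_j(\rho\log\rho-\rho+1)$. Together with~\eqref{eq:rho means}, this gives
\[
\sum_j\E^*\mu_j(-\rho\log\rho)=O_K(T^{-1/2}).
\]

\emph{Step 4: rounding.} Let $G$ be the coloring $\mathbf1_{\{\rho>1/2\}}$. Pointwise, $|G-\rho|\le-2\rho\log\rho$. By~\eqref{eq:almost monotone} and $\nu_0(F)\ge\kappa_0/(2K)$, we have $\E^*\viol_{\pi_1}(\rho)=o(1)$. The marginals of $\pi_1$ are mixtures of the $\mu_j$, so
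\[
\E^*\Big[\sum_j|\mu_j(G)-a_j|+\viol_{\pi_1}(G)\Big]=O_K(T^{-1/2})+o(1).
\]
Take $T$ large and then $\xi_2$ small. Some outcome of $G$ then satisfies~\eqref{eq:calibrated}, contrary to Proposition~\ref{prop:code}.
\end{proof}

\subsection{Disjunctions and almost complete expansion}\label{sec:or}
From now on, $a=1-1/e$.

\begin{prop}\label{prop:or}
For every $\eta\in(0,\frac12)$ there are a constant $\xi_3>0$, a law $\lambda_0$ of density $a$, a law $\lambda_1$ of density at most $a+\eta$, and a law $\pi_3$ on implications, with the following property. Suppose that $\Phi$ is far and that $F$ is a coloring with $\viol_{\pi_3}(F)\le\xi_3$ and $\lambda_0(F)\ge\eta$. Then $\lambda_1(F)\ge1-\eta$.
\end{prop}

\begin{proof}
Put $b=\eta/12$. Apply Proposition~\ref{prop:and} with $K$ so large that
\begin{equation}\label{eq:K}
\frac3{\sqrt K}\le\frac\eta{12}\qquad\text{and}\qquad\Big(\frac\eta{72}\Big)^2\log\big(b\sqrt K\big)\ge2.
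\end{equation}
For $u\in[0,b]$, let $Y_u$ be a Poisson process with intensity
\[
\frac{\nu_0}{\kappa_0}+u\sum_{i=0}^{11}\frac{\nu_i}{\kappa_i}.
\]
The law of $\bigvee Y_u$ has density $1-e^{-1-12u}$. Let $\lambda_0$ and $\lambda_1$ be these laws for $u=0$ and $u=b$. Let $\pi_3$ be the uniform mixture of thirteen laws. Twelve are those of $(\bigvee Y_b,\bigvee(Y_b+h))$ with $h\sim\nu_i$. The last is that of $(\bigvee(Y_b+P),\bigvee(Y_b+Q))$ with $(P,Q)\sim\pi_2$.

Write $F(Y)$ for $F(\bigvee Y)$. Now $o(1)$ tends to $0$ as $\xi_3\to0$, uniformly in $\Phi$, $F$ and $u$. Define
\[
I_i^\pm=\frac1{\kappa_i}\,\nu_i\big(\{h:\ F(Y_u+h)-F(Y_u)=\pm1\}\big),\qquad S=\sum_iI_i^+,
\]
and put $\sigma(u)=\E S$ and $\varphi(u)=\E F(Y_u)$. The law of $Y_u$ is at most a constant multiple of the law of $Y_b$. Hence $\E I_i^-=o(1)$, and the Margulis--Russo formula gives
\begin{equation}\label{eq:russo}
\varphi'(u)=\sigma(u)+o(1).
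\end{equation}

For the same reason, with probability $1-o(1)$ the coloring $h\mapsto F(Y_u+h)$ has $\pi_2$-violation at most $\xi_2$. Suppose that this is so and that $I_0^+\ge1/K$. Then $F(Y_u)=0$, and Proposition~\ref{prop:and} gives $S\ge K$. It follows that $(I_0^+)^{1/2}\le\sqrt S\le S/\sqrt K$. So, with probability $1-o(1)$,
\[
(I_0^+)^{1/2}\le\frac{1+S}{\sqrt K}.
\]
Since $I_0^+\le1/\kappa_0$ always, Lemma~\ref{lem:iso} yields
\begin{equation}\label{eq:ode}
\varphi(u)\big(1-\varphi(u)\big)\le\frac{3(1+\sigma(u))}{\sqrt K}+3\sqrt{u\sigma(u)}+o(1).
\end{equation}

Assume that $\varphi(0)\ge\eta$ and $\varphi(b)<1-\eta$, and let $\xi_3$ be small. By~\eqref{eq:russo}, $\varphi$ stays in $[\frac\eta2,1-\frac\eta2]$. So the left side of~\eqref{eq:ode} is at least $\eta/4$. For $u\ge K^{-1/2}$ we obtain
\[
\frac\eta{12}\le3u\sigma(u)+3\sqrt{u\sigma(u)},
\]
and hence $u\sigma(u)\ge(\eta/72)^2$. By~\eqref{eq:K}, the integral of $\sigma$ over $[K^{-1/2},b]$ is at least $2$. By~\eqref{eq:russo} it is at most $1+o(1)$. This is a contradiction.
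\end{proof}

\subsection{Tensorization}\label{sec:tensor}

\begin{prop}\label{prop:tensor}
There is a constant $B$ with the following property. For every $r\in\N$ there are laws $\alpha_0,\alpha_1$ on predicates and a law $\Pi$ on implications such that:
\begin{enumerate}
\item $\alpha_0$ has density $a^r$.
\item At a satisfying assignment, an $\alpha_1$-random predicate is true with probability at most $(a+2\delta)^{r-1}$. So is the conclusion of a $\Pi$-random implication.
\item If $\Phi$ is far, then every coloring satisfies
\begin{equation}\label{eq:tensor}
\alpha_1(F)+Br\,\viol_\Pi(F)^\delta\ge(1-\delta^2)^r\alpha_0(F)^\delta.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:or} with $\eta=\delta^{1/\delta}\le\delta^2$. Let $\top$ be the constant true predicate. Let $\lambda$ be the law that draws $\top$ with probability $\delta$ and otherwise draws from $\lambda_1$. Its density is at most $a+2\delta$. Let $\pi$ be the equal mixture of $\pi_3$ and the law of $(P,\top)$ with $P\sim\lambda_0$.

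Suppose that $\Phi$ is far, and put $B=\max\{2,2/\xi_3\}$. We claim that every coloring satisfies
\begin{equation}\label{eq:one coordinate}
\lambda(F)+B\,\viol_\pi(F)^\delta\ge(1-\delta^2)\lambda_0(F)^\delta.
\end{equation}
If $F(\top)=0$, then $\viol_\pi(F)\ge\lambda_0(F)/2$, and the claim holds. It also holds if $\viol_\pi(F)\ge\xi_3/2$. Assume that neither case occurs. If $\lambda_0(F)<\eta$, then $\lambda(F)\ge\delta=\eta^\delta\ge\lambda_0(F)^\delta$. If $\lambda_0(F)\ge\eta$, then $\lambda(F)\ge1-\eta$ by Proposition~\ref{prop:or}. This proves the claim.

Put $p=1/\delta$, and let $g$ be a $[0,1]$-valued function on predicates. Integrate~\eqref{eq:one coordinate} over the level sets of $g$. Jensen's inequality on the left and Minkowski's inequality on the right give
\begin{equation}\label{eq:functional}
\lambda(g)+B\,\viol_\pi(g)^\delta\ge(1-\delta^2)\|g\|_{L_p(\lambda_0)}.
\end{equation}

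Identify an ordered $r$-tuple of predicates with the conjunction of its entries, and put $\alpha_0=\lambda_0^{\otimes r}$ and $\alpha_1=\lambda^{\otimes r}$. Let $\Pi_i$ be the following law on implications between tuples. The first $i-1$ entries are drawn from $\lambda_0$ and the last $r-i$ from $\lambda$. These entries are the same in the premise and the conclusion. The two $i$th entries form a pair drawn from $\pi$. Let $\Pi$ be the average of $\Pi_1,\ldots,\Pi_r$. Then (1) and (2) hold.

Let $g_i(P_1,\ldots,P_i)$ be the average of $F(P_1,\ldots,P_r)$ over independent $P_{i+1},\ldots,P_r\sim\lambda$. Let $\Psi_i$ be the norm of $g_i$ in $L_p(\lambda_0^{\otimes i})$. Apply~\eqref{eq:functional} to $g_i(P_1,\ldots,P_{i-1},\cdot)$, and take $L_p$ norms in $P_1,\ldots,P_{i-1}$. Since $p\delta=1$ and $x\mapsto x_+$ is convex,
\[
\Psi_{i-1}+B\,\viol_{\Pi_i}(F)^\delta\ge(1-\delta^2)\Psi_i.
\]
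Now $\Psi_0=\alpha_1(F)$ and $\Psi_r=\alpha_0(F)^\delta$. By concavity, $\sum_i\viol_{\Pi_i}(F)^\delta\le r\,\viol_\Pi(F)^\delta$. Iterating over $i$ gives~\eqref{eq:tensor}.
\end{proof}

\subsection{The network}
Let $r$ be the least integer such that $N=a^{-r}$ is at least $M^{1/(\delta d)}$. Put $R=(a+2\delta)^{-r}$, so that $N^{1-O(\delta)}\le R\le N$. We first describe a network on a countable set, and make it finite at the end.

\subsubsection{Construction}
During the time interval $[0,1]$, three independent Poisson streams act on an initially empty multiset $Y$.
\begin{enumerate}
\item[(i)] At rate $N$, a predicate drawn from $\alpha_0$ is added to $Y$.
\item[(ii)] At rate $R$, a predicate drawn from $\alpha_1$ is added to $Y$.
\item[(iii)] At rate $R$, an implication $(P,Q)$ is drawn from $\Pi$. First $P$ is added to $Y$, and then it is replaced by $Q$.
\end{enumerate}
Let $\Gamma$ list the successive predicates $\bigvee Y$, including the intermediate ones in (iii), followed by $\top$. It starts at $\bot=\bigvee\varnothing$, and each of its terms implies the next. Let $Y_u$ be the multiset at time $u$. Let $W_u\subseteq Y_u$ be the part contributed by (ii) and (iii).

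Define $\Gamma'$ and $Y'_u$ in the same way, using the same streams (ii) and (iii) and an independent copy of (i). Let $u\in[0,1]$ be uniform. The capacity of a pair of predicates is the expected number of times that $\Gamma$ or $\Gamma'$ steps between them, divided by two. Its demand is the probability that it equals $\{\bigvee Y_u,\bigvee Y'_u\}$.

Three facts follow from the shape of this definition. They hold for \emph{any} law on two chains of implications from $\bot$ to $\top$ with one vertex chosen on each.
\begin{itemize}
\item Every cut satisfies $\cp(F)\ge\sep(F)$.
\item Evaluation at an assignment satisfies $\cp(F)=\sep(F)=1$.
\item If $\sep(F)=0$ then $\dm(F)\le\cp(F)$. Indeed, if the two chosen vertices have different colors, then one of the two paths changes color at least twice.
\end{itemize}
The first is part (1) of Theorem~\ref{thm:network}. The third gives~\eqref{eq:main} when $\sep(F)=0$.

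\subsubsection{Satisfiable formulas}
Let $F$ be evaluation at a satisfying assignment. By Proposition~\ref{prop:tensor}(2), the probability that $W_u$ contains no true predicate is at least $\exp(-2R(a+2\delta)^{r-1})\ge e^{-2/a}$. Each copy of stream (i) contains no true predicate by time $u$ with probability $e^{-u}$. Hence
\[
\dm(F)\ge e^{-2/a}\int_0^12e^{-u}(1-e^{-u})\ud u=e^{-2/a}a^2>\frac1{60}.
\]

\subsubsection{Far formulas}
Let $\sep(F)=1$. Complementing $F$ does not change~\eqref{eq:main}, so assume that $F(\bot)=0$ and $F(\top)=1$. Write $Y=Y_u$, and let $F_Y$ be the coloring $h\mapsto F(\bigvee(Y+h))$. Abbreviate $F(\bigvee Y)$ to $F(Y)$, and define
\[
I=N\,\alpha_0\big(\{F_Y\ne F(Y)\}\big),\qquad J=R\,\alpha_1\big(\{F_Y\ne F(Y)\}\big),\qquad V=R\,\viol_\Pi(F_Y).
\]
The number of color changes along $\Gamma$ is one plus twice the number of changes from $1$ to $0$. Counting changes with the Mecke formula gives
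\begin{equation}\label{eq:count}
\E[I+J]\le\cp(F),\qquad\E\big[I\,\mathbf1_{\{F(Y)=1\}}+V\big]\le\frac{\cp(F)-1}2.
\end{equation}
Conditioned on $u$ and $W_u$, the multiset $Y-W_u$ is a Poisson process with intensity $uN\alpha_0$. So Lemma~\ref{lem:iso} gives
\begin{equation}\label{eq:dem}
\dm(F)=2\,\E\Var\big(F(Y)\mid u,W_u\big)\le6\,\E\min\{I,\sqrt I\}.
\end{equation}

We claim that, pointwise,
\begin{equation}\label{eq:pointwise}
\min\{I,\sqrt I\}\le\frac1{\sqrt N}+N^{O(\delta)}\left(\frac{I+J}{\sqrt N}+I\,\mathbf1_{\{F(Y)=1\}}+V\right).
\end{equation}
This is clear if $F(Y)=1$ or if $I<N^{-1/2}$. Otherwise $\alpha_0(F_Y)=I/N\ge N^{-3/2}$. Apply~\eqref{eq:tensor} to $F_Y$. One of the two terms on its left side is at least half of its right side.

If it is the first term, then $\alpha_1(F_Y)\ge N^{-O(\delta)}$, so $J\ge N^{1-O(\delta)}$. In this case
\[
\sqrt I\le\frac{I+N}{\sqrt N}\le N^{O(\delta)}\frac{I+J}{\sqrt N}.
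\]
If it is the second term, then
\[
V\ge R\,\frac{(1-\delta^2)^{r/\delta}}{(2Br)^{1/\delta}}\cdot\frac IN\ge N^{-O(\delta)}I.
\]
Here we used that $r=O(\log N)$ and that $N$ is large in terms of $B$ and $\delta$. This is the only use of the size of $B$, and it is the reason that the exponents do not depend on $d$. This proves~\eqref{eq:pointwise}.

Combining~\eqref{eq:count}, \eqref{eq:dem} and~\eqref{eq:pointwise},
\begin{equation}\label{eq:ideal}
\dm(F)\le N^{O(\delta)}\Big(\frac1{\sqrt N}+\cp(F)-1\Big).
\end{equation}

\subsubsection{Making the network finite}
Let $\mathcal S$ be the total number of elementary draws made in sampling the two paths. An elementary draw is a Poisson count, a choice of component in a mixture, or a sample from Proposition~\ref{prop:code}. The paths have $O(\mathcal S)$ steps.

The number of draws used by a sample from $\lambda_0$, $\lambda$ or $\pi$ is an iterated compound Poisson variable with constant parameters. So its exponential moment is bounded by a constant. An event of one of the streams uses $r$ such samples, and the number of events is Poisson with mean at most $4N$. By Jensen's inequality and independence, $\E e^{\mathcal S/r}\le e^{B'N}$ for a constant $B'$. Hence there is a constant $B''$ such that
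\[
\E\big[\mathcal S\,\mathbf1_{\{\mathcal S>B''Nr\}}\big]\le e^{-N}.
\]

Discard the outcomes with $\mathcal S>B''Nr$. The arrival times and $u$ matter only through their relative order, which is uniform given the counts. Since $M^{1/d}\le N^\delta$, the remaining outcomes and the predicates in them number at most $\exp(N^{1+2\delta})$ for large $M$. Their probabilities are products of rational numbers and Poisson weights with computable parameters. We can therefore list them, and replace them by rational numbers of sum $1$ with total error at most $e^{-N/2}$, in time $\exp(O(N^{1+2\delta}))$.

This defines a finite network, for which the three facts above remain exactly true. Extend any of its cuts by $0$ to the discarded predicates. Its capacity and demand in the two networks then differ by at most $1/N$. The same holds for evaluation at an assignment. So the bound $\frac1{60}$ gives part (2) of Theorem~\ref{thm:network}, and~\eqref{eq:ideal} gives~\eqref{eq:main} with a universal constant $A$. \qed

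\section{Historical overview and directions for further research}\label{sec:history}

\subsection{Integrality gaps and hardness}
Khot and Vishnoi~\cite{KV15} showed that the Goemans--Linial gap is unbounded. Naor and Young~\cite{NY17} found its sharp lower bound using the Heisenberg group. For uniform demands, \cite{OAI-gap} obtains the lower bound $\sqrt{\log n}/(\log\log n)^3$, up to a constant factor. These results concern one relaxation. Hardness within every constant factor was derived from the Unique Games Conjecture in~\cite{CKKRS06,KV15}, and a quantitative strengthening of that conjecture gives a power of $\log\log n$~\cite{CKKRS06}. A proof of the conjecture appears in the preprint~\cite{OAI-UG}. We use neither it nor any theorem of~\cite{OAI-hard}.

\subsection{Treewidth}
Chlamt\'a\v c, Krauthgamer and Raghavendra~\cite{CKR10} gave a constant-factor approximation for each fixed treewidth. Gupta, Talwar and Witmer~\cite{GTW13} achieved the factor $2$ in time $n^{O(k)}$, and~\cite{CMV24} did so in time $2^{2^{O(k)}}n^{O(1)}$. The lower bounds in~\cite{GTW13} are $\frac{17}{16}-\e$ for treewidth two, and $2-\e$ for large constant treewidth under the Unique Games Conjecture. Theorem~\ref{thm:main} shows that the ratio must grow almost like $\sqrt{\log k}$ once the running time is polynomial in $k$ as well.

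\subsection{Sources of the method}
Recursive edge replacement was used for Sparsest Cut in~\cite{LR10} and for its hardness in~\cite{GTW13}. The principle that a cheap cut must be nearly monotone at most scales is central to the work of Cheeger and Kleiner~\cite{CK10} and to~\cite{NY17}.

Sections~\ref{sec:code} and~\ref{sec:and} take three ideas from the outline of~\cite{OAI-hard}. These are the encoding by matrix minors tested along rank-one directions, the decoding of calibrated order-preserving valuations, and the extraction of such a valuation from a long conjunction by an entropy argument. Our versions are short because we allow a subexponential encoding of constant degree, as in Khot's work on Minimum Bisection~\cite{Kho06}. Proposition~\ref{prop:or} resembles the expansion condition studied by Bansal and Khot~\cite{BK09}, and Proposition~\ref{prop:tensor} follows the usual tensorization of hypercontractive inequalities. The contribution of the present paper is the amplification in Sections~\ref{sec:or} and~\ref{sec:tensor} and the resulting inequality~\eqref{eq:main} with its square root.

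\subsection{Open problems}
The main remaining question is the correct exponent in terms of $n$. We use $\sqrt N$ levels of nesting, each of which multiplies the number of vertices by about $\exp(N^{1+2\delta})$. This leaves the treewidth unchanged but lowers the exponent in $n$ from $\frac12$ to $\frac13$. We do not know whether this loss can be avoided, or whether some algorithm improves on Goemans--Linial in terms of $n$. We have not proved an upper bound in terms of $k$, and our argument does not apply to uniform demands. It would also be interesting to weaken the assumption of Theorem~\ref{thm:main}. Subexponential time is forced only by the length of the code in Section~\ref{sec:code}.

\end{document}
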